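\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\git}{/\!\!/}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\vol}{vol}
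\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\heading}[1]{\par\vspace{.5cm}\textbf{#1}\par\nobreak\bigskip}

\begin{document}

\title[Stringy E-function of moduli of principal Higgs bundles]
{The stringy E-function of the moduli space of Higgs bundles with semisimple structure group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary connected semisimple group $G$, consider the moduli space $\bM$ of semistable $G$-Higgs pairs on a curve of genus $g\ge2$. We express the stringy E-function of $\bM$ as a finite sum of ordinary equivariant E-polynomials with explicit coefficients. For every $G$ and $g$, this determines the stringy Euler number of $\bM$ and the whole stringy E-function of the character variety. For simple $G$ and large $g$ we deduce that the stringy E-function of $\bM$ is not a polynomial.
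\end{abstract}
\maketitle

\section{Introduction}

Fix a connected complex semisimple group $G$ and a smooth projective curve $X$ whose genus $g$ is at least two. We write $\bM$ for the moduli space of semistable $G$-Higgs pairs on $X$, of all topological types, and $\bM_B=\Hom(\pi_1X,G)\git G$ for the character variety. Both have dimension $(2g-2)\dim G$ and canonical Gorenstein singularities, so they have a stringy E-function in the sense of \cite{Bat}. For $G=SL(2)$, Kiem and Yoo \cite{KY} computed $E_{st}(\bM)$ from Kirwan's desingularization and showed that $\bM$ has a symplectic desingularization exactly when $g=2$. Our purpose is to give a formula for $E_{st}(\bM)$ for every $G$.

The existence of symplectic desingularizations has since been treated by local methods, in \cite{Tir,BS} for type $A$ and in \cite{HSS,Shu,Nam} for general groups. These methods do not give the stringy invariants. The latter have been studied in orbifold situations, namely in type $A$ with coprime rank and degree \cite{HT,GWZ1}, and for all $G$ when the fundamental group is abelian \cite{FGZ}. For $g\ge2$ and groups outside type $A$ we know of no computation in the literature, even of the stringy Euler number.

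To state the result, let $\bar G$ be the adjoint group. For a Levi subgroup $L\subset G$, let $N_L$ be its normalizer in $\bar G$, and let $\Theta_L$ be the space of conjugacy classes of a maximal compact subgroup of $N_L$. For $\theta\in\Theta_L$, let $L^\theta\subset L$ be the fixed subgroup and put $A_\theta=\pi_0(Z_{N_L}(\theta))$. We write $\bR(K)$ for Simpson's representation space of framed $K$-Higgs pairs, and $E_\sigma$ for the E-polynomial weighted by the trace of $\sigma$. In \eqref{eq:Z} we define an explicit rational function $Z_L(\theta,\sigma;q)$ in terms of $g$ and the root hyperplanes in the center of $\mathrm{Lie}\,L$.

\begin{theorem}\label{thm:main} (Theorems \ref{thm:formula} and \ref{thm:betti}, Corollary \ref{cor:pole}.) Put $q=uv$.\\
(1) For every $G$ and every $g\ge2$,
\begin{equation}\label{eq:main}
E_{st}(\bM)=\sum_L\int_{\Theta_L}\frac{q^{(g-1)(\dim G-\dim L^\theta)}}{|A_\theta|}
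\sum_{\sigma\in A_\theta}Z_L(\theta,\sigma;q)\,
\frac{E_\sigma(\bR(L^\theta))}{E_\sigma((L^\theta)^\circ)}\,d\chi(\theta),
\end{equation}
where $L$ runs over the conjugacy classes of Levi subgroups, including $G$.\\
(2) The same formula holds for $\bM_B$. There the last fraction is a polynomial in $q$, determined by root data and the degrees of unipotent characters. Setting $q=1$ gives the stringy Euler number $e_{st}(\bM)=e_{st}(\bM_B)$.\\
(3) If $G$ is simple and $g$ is sufficiently large, $E_{st}(\bM)$ has a pole along $uv=e^{2\pi i/\nu}$, where $\nu=(g-1)\dim G-g\rk G$.
\end{theorem}

The integral is taken against the compactly supported Euler characteristic. The integrand has finitely many values, so \eqref{eq:main} is a finite sum. For example, with $s=2g-2$, the group $G_2$ has
\begin{equation}\label{eq:G2}
e_{st}(\bM)=72^s+8\cdot9^s+3\cdot8^s+\frac{18\cdot4^s}{5s-1}
+\frac{2+6\cdot3^s-8\cdot4^s}{3s-1}+\frac{12\cdot4^s+6\cdot2^s}{(3s-1)(5s-1)}.
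\end{equation}
For $SL(2)$ we correct the stringy Euler number given in \cite{KY} (see \S6.2).

Two things are left open. We do not evaluate the ordinary two-variable polynomials $E_\sigma(\bR(K))$ on the Higgs side for general $K$. We also do not know whether $E_{st}(\bM)$ can be a polynomial for a simple group of higher rank and small $g$.

The proof uses no explicit desingularization. We interpret $E_{st}$ as a volume over $\mathbb F_q((t))$ and write this volume as an Euler integral over Bruhat--Tits buildings. For smooth quotient stacks, convex subsets of the building were used for this purpose by Groechenig, Wyss and Ziegler \cite{GWZ2}. Our stack is singular, and we impose its moment map equation by a Fourier transform, as Hausel \cite{Hau} did over finite fields. Rational singularities give convergence, as in \cite{AA}. We then evaluate the oscillatory integral exactly, one depth at a time. The nilpotent critical points cancel, and the semisimple ones lead to twisted Levi subgroups. This step is modelled on Witten's nonabelian localization \cite{Wit} and on the construction of tame supercuspidal representations \cite{MP,Yu}.

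In \S2 we describe the moduli spaces as Hamiltonian reductions and define $Z_L$. In \S3 we pass to the building, and in \S4 we evaluate the integral. In \S5 we find the character degrees of the finite forms of $L^\theta$, which may be disconnected. Theorem \ref{thm:main} and the examples are proved in \S6.

\section{Preliminaries}

\heading{2.1. Stringy E-function}

Let $Y$ be a variety of pure dimension $d$ with canonical singularities, and let $\varpi$ be a nowhere vanishing $d$-form on its smooth locus. Take a log resolution with exceptional divisors $D_i$, discrepancies $a_i$ and open strata $D_J^0$. Then
\[
E_{st}(Y)=\sum_JE(D_J^0)\prod_{j\in J}\frac{uv-1}{(uv)^{a_j+1}-1},
\qquad e_{st}(Y)=\lim_{u,v\to1}E_{st}(Y).
\]
Spread these data out over a finitely generated ring $B\subset\cc$, and let $k$ be a finite field over $B$ with $q$ elements. Let $N_{st}(Y,k)$ be the same sum with $|D^0_J(k)|$ and $q$ in place of $E(D_J^0)$ and $uv$. The change of variables formula gives
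\begin{equation}\label{eq:vol}
\int_{Y(k[[t]])}|\varpi|=q^{-d}N_{st}(Y,k);
\end{equation}
see \cite{Ito,Yas}. We return to Hodge numbers by the following theorem of Katz.

\begin{theorem}\label{thm:katz} (\cite[Appendix]{HRV}) If two separated $B$-schemes of finite type have equally many points over every finite field over $B$, then their complex fibers have the same E-polynomial.
\end{theorem}

For an automorphism $\sigma$ of finite order of a quasi-projective variety $Y$, put
\[
E_\sigma(Y)=\sum_{i,a,b}(-1)^i\tr\big(\sigma\,|\,H^{a,b}(H^i_c(Y))\big)u^av^b,
\]
and let $Y_\sigma$ be the form of $Y$ over $k$ whose Frobenius is twisted by $\sigma$. Suppose that $\sigma$ lies in a linear algebraic group $C$ acting on $Y$, with all components defined over $B$. Then $E_\sigma(Y)$ and $|Y_\sigma(k)|$ depend only on the class of $\sigma$ in $\pi_0(C)$. By Lang's theorem, the number of $k$-points of the stack $[Y/C]$, each weighted by $1/|\mathrm{Aut}|$, is
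\begin{equation}\label{eq:lang}
\frac1{|\pi_0(C)|}\sum_{\sigma\in\pi_0(C)}\frac{|Y_\sigma(k)|}{|C^\circ_\sigma(k)|}.
\end{equation}

\heading{2.2. Higgs pairs}

Fix $x_0\in X$. For a reductive group $K$, the space $\bR(K)$ parameterizes semistable $K$-Higgs pairs with vanishing rational Chern classes and a frame at $x_0$ \cite[\S9]{Sim}. We have $\bM=\bR\git G$ with $\bR=\bR(G)$. The locus in $\bR$ fixed by $Z(L)^\circ$ and by $\theta\in\Theta_L$ is $\bR(L^\theta)$.

Until the end of the proof of Theorem \ref{thm:formula} we treat the \emph{Higgs case} and the \emph{Betti case} together. In the Betti case, $\bR(K)$ means $\Hom(\pi_1X,K)$ and $\bM$ means $\bM_B$. The two moduli spaces are homeomorphic, and they have isomorphic \'etale neighborhoods at corresponding points. The representation spaces also have the same singularities \cite[\S\S9--10]{Sim}.

Let $\langle\,,\rangle$ be the Killing form of $\fg$. We realize $\bR$ as the zero scheme of an equivariant map $\mu:\bP\to\fg$, where $\bP$ is a smooth $\bar G$-variety with a good quotient and an invariant 2-form $\omega$.

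In the Higgs case, $\bP$ parameterizes framed semistable pairs $(E,\phi)$ with $\phi\in H^0(\ad E\otimes K_X(x_0))$, and $\mu$ is the residue of $\phi$. An endomorphism of a semistable Higgs vector bundle that vanishes at $x_0$ is zero, so framed pairs have no automorphisms. Hence $\bP$ is affine over the moduli space of unframed pairs \cite{Sch}, which is its good quotient. The deformation complex
\begin{equation}\label{eq:def}
\ad E(-x_0)\longrightarrow\ad E\otimes K_X(x_0)
\end{equation}
is Serre self-dual and has $\mathbb H^0=\mathbb H^2=0$. Thus $\bP$ is smooth and symplectic, with moment map $\mu$ (cf. \cite{Mar}). The image of $H^0(\ad E\otimes K_X(x_0))$ in $T_z\bP$ is a Lagrangian subspace $\Lambda_z$. These subspaces form a constructible $\bar G$-invariant family.

In the Betti case, define $\ell:G\to\fg$ by $\langle\ell(h),\xi\rangle=\tr(\Ad h\circ\ad\xi)$. Then $\ell(\exp y)=y+O(y^3)$. Choose an invariant function on $G$ which is nonzero at $1$ and vanishes on the rest of $\ell^{-1}(0)$. Let $\bP\subset G^{2g}$ be the locus where this function is nonzero at $\prod[a_i,b_i]$, and put $\mu=\ell(\prod[a_i,b_i])$. We take for $\omega$ the quasi-Hamiltonian form of \cite{AMM}.

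For a Levi subgroup $L$, let $\bP^L$ be the union of those components of the fixed locus of $Z(L)^\circ$ which meet $\bR$. We may assume $\bP^G=\bP$. The variety $\bP^L$ is smooth and $\mu(\bP^L)\subset\fl$. It has a Liouville or Haar volume form, which $N_L$ preserves up to sign.

\begin{proposition}\label{prop:P} Let $I$ be the ideal of $\bR$ in $\bP$.
\begin{enumerate}
\item[(a)] The form $\omega$ is nondegenerate along $\bR$, and $d\langle\mu,\xi\rangle\equiv\iota_\xi\omega$ modulo $I^2$ for $\xi\in\fg$.
\item[(b)] If $c$ is central in $\fl$, the function $\langle\mu,c\rangle$ on $\bP^L$ lies in $I^2\mathcal O_{\bP^L}$.
\item[(c)] If a reductive group $D\subset\bar G$ fixes $z\in\bR$, then $T_z\bP\cong\fg^{\oplus2g}$ as $D$-modules.
\item[(d)] If the vector field of a semisimple $c\in\fl$ vanishes at $z\in\bR\cap\bP^L$, then $z\in\bP^{Z_L(c)}$.
\item[(e)] The points that are stable for $L/Z(L)$ are dense in $\bP^L$.
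\item[(f)] $\bR$ has codimension $\dim G$ and rational singularities. It is a $\bar G$-torsor over an open set $\bM^0\subset\bM$ whose complement has codimension at least two, and the preimage $\bR^0$ of $\bM^0$ is dense in $\bR$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the Higgs case first. Part (a) is the moment map identity, and (b) is the residue theorem for $\langle\phi,c\rangle$. The $D$-isotypic summands of $(\ad E,\ad\phi)$ have degree zero by semistability, so Riemann--Roch for \eqref{eq:def} gives (c). A semisimple infinitesimal automorphism reduces the pair to its centralizer, which is (d).

In the Betti case, (c) and (d) are immediate. By the quasi-Hamiltonian axioms, $\omega$ is nondegenerate over $1\in G$, and $\iota_\xi\omega$ is the pull-back of $\frac12\langle h^{-1}dh+dh\,h^{-1},\xi\rangle$. For $h=\exp y$ this is $\langle dy,\xi\rangle+O(y^2)$, which proves (a). On $\bP^L$ the product of commutators lies in $[L,L]$, where $\langle\ell,c\rangle$ vanishes to second order at $1$. This proves (b).

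By \cite[\S7]{HSS}, $\Hom(\pi_1X,G)$ is a complete intersection of dimension $(2g-1)\dim G$ with rational singularities. Also, the irreducible representations are dense in $\Hom(\pi_1X,L)$ \cite{HSS,Shu}. Simpson's theorems transfer these facts to the Higgs case. Stability is open, so (e) follows.

At a closed orbit with stabilizer $D\subset\bar G$, the slice is the quadratic cone in a symplectic $D$-module $H^1$ \cite[Theorem 10.4]{Sim}. The corresponding stratum of $\bM$ therefore has even dimension $\dim(H^1)^D$. If $D$ is finite, then $H^1\cong\fg^{\oplus(2g-2)}$, so the stratum is open only for $D=1$. This proves (f).
\end{proof}

Dividing the volume form of $\bP$ by those of $\fg$ and $\bar G$ gives a nowhere vanishing form $\varpi$ on $\bM^0$. By (f) and Boutot's theorem, \S2.1 applies to $(\bM,\varpi)$.

\heading{2.3. The functions $Z_L$}

Let $T\subset L$ be a maximal torus, $W$ the Weyl group of $G$, and $\fz$ the center of $\fl$. Let $\theta,\sigma\in N_L$ commute. By a \emph{flat} we mean a subspace $Y\subset\fz$ which is cut out by roots and is stable under $\theta$ and $\sigma$. Let $\mathsf m$ be the M\"obius function of the poset of flats. Let $Y(r)$ be the $e^{2\pi ir}$-eigenspace of $\theta$ in $Y$; it has the same dimension as $Y(-r)$. Let $n(Y)$ be the number of roots not vanishing on $Y$, and put
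\[
\nu(Y)=(g-1)n(Y)-\dim Y.
\]
This is positive for $Y\neq0$, since $n(Y)\ge2\dim Y$. Define $Z_G=1$, and for $L\ne G$
\begin{equation}\label{eq:Z}
Z_L(\theta,\sigma;q)=\sum_{Y_\bullet}\sum_{r_\bullet}\prod_{i=1}^j
\Big(\frac{q^{e_i}}{1-q^{-\nu(Y_i)}}\sum_{Y_{i-1}\subset Y\subset Y_i}\mathsf m(Y,Y_i)\,q^{\dim Y(r_i)}\Big).
\end{equation}
The first sum is over chains of flats $0=Y_0\subsetneq\dots\subsetneq Y_j=\fz$. The second is over $r_1,\dots,r_j\in|W|^{-1}\zz$ with $0<r_i-r_{i+1}\le1$, where $r_{j+1}=0$. The exponents are
\[
e_i=\sum_{r_{i+1}<r<r_i}\dim Y_i(r)-(g-1)(r_i-r_{i+1})\,n(Y_i).
\]
They are integers in every nonzero term, because a vector in $Y_i(r_i)$ with the required centralizer has eigenvalues on the relevant root spaces that are permuted by $e^{2\pi ir_i}$; more precisely, this shows that each $r_i(n(Y_i)-n(Y_{i-1}))$ is an integer, and only the sum $\sum e_i$ occurs in \eqref{eq:Z}. The innermost sums vanish at $q=1$. Hence $Z_L$ is regular there, and summing over each $r_i$ modulo $\zz$ gives
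\begin{equation}\label{eq:Z1}
Z_L(\theta,\sigma;1)=\sum_{Y_\bullet}\prod_{i=1}^j\frac{\beta(Y_{i-1},Y_i)}{\nu(Y_i)},\qquad
\beta(Y',Y'')=\sum_{Y'\subset Y\subset Y''}\mathsf m(Y,Y'')\dim Y.
\end{equation}

For a finite sum $Q=\sum_{r>0}c_rt^{-r}$ with $c_r\in\ft$, let $\irr Q$ be the sum, over all roots $\alpha$, of the pole order of $\alpha(Q)$.

\begin{lemma}\label{lem:Z}
Over $k$, we have $Z_L(\theta,\sigma;q)=\sum_Qq^{-(g-1)\irr Q}$. The sum is over those $Q$ with $c_r\in\fz(-r)_\sigma(k)$ whose coefficients have common centralizer $L$.
\end{lemma}

\begin{proof}
Consider the smallest intersection of root hyperplanes that contains all $c_{r'}$ with $r'\ge r$. It is a flat. As $r$ decreases, it jumps from $Y_{i-1}$ to $Y_i$ at numbers $r_1>\dots>r_j>0$, and $\irr Q=\sum(r_i-r_{i+1})n(Y_i)$. By M\"obius inversion, the innermost sum in \eqref{eq:Z} counts the choices for $c_{r_i}$. For $r_{i+1}<r<r_i$, the coefficient $c_r$ is an arbitrary rational point of $Y_i(-r)$. Increasing the gap $r_i-r_{i+1}$ by one multiplies the contribution by $q^{-\nu(Y_i)}$. Summing these geometric series gives \eqref{eq:Z}.
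\end{proof}

\section{Integration over the building}

In this section we write $N_{st}(\bM,k)$ as a limit of oscillatory integrals.

We use finitely many constructible statements about finitely many complex varieties: those of \S2.2, standard facts on semisimple and nilpotent elements, and some resolutions of singularities. We take $B$ so large that they hold over every finite field $k$ over $B$. We also require $B$ to contain $1/m$ and $\zeta_m=e^{2\pi i/m}$, for an integer $m$ chosen below. Put $F=k((t))$. Fix a nontrivial character $\psi_0$ of $k$ and set $\psi(\sum a_it^i)=\psi_0(a_0)$.

We cover $\bP\git G$ by finitely many affine open sets. We work over one of them at a time, keeping only the points whose image in $\bP\git G$ reduces to a prescribed point of $\bM(k)$, and we sum over $\bM(k)$ at the end. This restriction is invariant and depends only on the reduction, so we omit it from the notation. Thus $\bP$ is a closed subvariety of a representation $V$ of $\bar G$.

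\heading{3.1. Inner forms and discs}

We recall some Bruhat--Tits theory \cite{BT,MP}. Let $\mathbf a$ be a closed alcove of $\bar G$, and let $\Omega=\pi_1(\bar G)$ be its stabilizer in the extended affine Weyl group. Then $H^1(F,\bar G)=\Omega$. A class $\gamma\in\Omega$ gives an inner form $\cG$, whose building $\cB$ satisfies $\cG(F)\backslash\cB=\mathbf a^\gamma/\Omega$. The map $x\mapsto\theta=\exp(2\pi ix)$ identifies $\mathbf a/\Omega$ with $\Theta_G$, and the stabilizer of $x$ in $\Omega$ with $\pi_0(Z_{\bar G}(\theta))$. Hence
\begin{equation}\label{eq:forms}
\coprod_{\cG}\cG(F)\backslash\cB=\{(\theta,\sigma):\theta\in\Theta_G,\ \sigma\in\pi_0(Z_{\bar G}(\theta))\},
\end{equation}
where $\cG$ always runs over $H^1(F,\bar G)$.

The class of $\cG$ twists every $\bar G$-variety $Y$, and we write $Y(F)$ for the points of the twist. For a representation such as $V$ or $\fg$, there are Moy--Prasad lattices $V_{x,r}\supset V_{x,r+}$ in $V(F)$. We say that $w\in V_{x,r}$ has depth $\ge r$ at $x$. On an apartment, this condition is a finite system of inequalities $\chi(x)+n\ge r$, with $\chi$ a weight and $n\in\zz$.

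Let $w=(w_1,\dots,w_j,w')$ be a tuple of $F$-points of $V$ or $\fg$, and let $s_i\in|W|^{-1}\zz$. Put
\[
\cB_r(w)=\{x\in\cB:\text{at $x$, each $w_i$ has depth $\ge-s_i$ and $w'$ has depth $\ge-r$}\}.
\]
This set is closed and convex. The least $r$ for which it meets a given closed chamber is the value of a linear program whose coefficients lie in a fixed finite set and whose constants lie in $|W|^{-1}\zz$. By Cramer's rule this value lies in $\eps\zz\cup\{-\infty\}$, where $1/\eps$ is a multiple of $|W|$ depending only on $G$ and $V$.

Cut the apartments along the hyperplanes $\chi(x)\in\eps\zz$, for the nonzero weights $\chi$ of $V\oplus\fg$, and subdivide barycentrically. This gives an invariant triangulation of $\cB$ in which the stabilizer of a simplex fixes it pointwise. For $r\in\eps\zz$, the set $\cB_r(w)$ is a subcomplex. The Euler integrals below are alternating sums over barycenters of simplices. Choose $m$ so that $m\eps\in\zz$ and $mx$ is a cocharacter for every barycenter $x\in\mathbf a$.

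Let $x$ be a barycenter, corresponding to $(\theta,\sigma)$. Conjugation by $t^x$ gives
\[
Y(F)=\{y\in Y_\sigma(k((t^{1/m}))):y(\zeta_mt^{1/m})=\theta\,y(t^{1/m})\}.
\]
For $a\in\frac1m\zz$, let $V(a)$ be the $\zeta_m^{ma}$-eigenspace of $\theta$ on $V_\sigma(k)$. Then $V_{x,r}=\prod_{a\ge r}V(a)t^a$.

Let $Y_x\subset Y(F)$ be the set of integral points. Setting $t^{1/m}=0$ maps $Y_x$ to $Y^\theta_\sigma(k)$, and we call the fibers \emph{discs}. For instance, $\cG_x$ is the stabilizer of $x$, the disc at $1$ is $\cG_{x,0+}$, and the quotient of these two groups is $Z_{\bar G}(\theta)_\sigma(k)$.

Suppose that $Y$ is smooth, with tangent space $\mathcal T$ at the center of a disc. Equivariant formal coordinates identify the disc with $\prod_{a>0}\mathcal T(a)t^a$. If $Y$ has an invariant volume form, we give $Y(F)$ the associated measure \emph{multiplied by $q^{\dim Y/2}$}. On a disc this is a Haar measure, of total mass $q^{\dim Y/2-\sum_{0<a\le1}a\dim\mathcal T(a)}$. When $\mathcal T$ is a self-dual representation of $\theta$, we obtain
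\begin{equation}\label{eq:disc}
\vol(\text{disc})=q^{-\dim\mathcal T(0)/2}.
\end{equation}
In particular, the measure on $\fg(F)$ is self-dual for $\psi\langle\,,\rangle$. The lattices $\fg_{x,-r}$ and $\fg_{x,r+}$ are dual to each other.

\heading{3.2. Two lemmas on convex sets}

\begin{lemma}\label{lem:kempf}
Let $r\in\eps\zz$ and let $x\in\cB_r(w)$ be a barycenter. Let $\bar w$ be the reduction of $(t^{s_1}w_1,\dots,t^{s_j}w_j,t^rw')$. Then $\cB_{r-\eps}(w)\ne\emptyset$ if and only if the closure of the geometric $\bar G$-orbit of $\bar w$ meets $\{w'=0\}$.
\end{lemma}

\begin{proof}
Suppose $\cB_{r-\eps}(w)\neq\emptyset$. The values of invariant polynomials do not depend on $x$, so every invariant of positive degree in $w'$ vanishes at $\bar w$. Thus $\bar w$ and $(\bar w_1,\dots,\bar w_j,0)$ have the same invariants, and their orbit closures meet.

For the converse it suffices, by the choice of $\eps$, to show that $\cB_{r'}(w)\ne\emptyset$ for some $r'<r$. We may assume $\bar w'\neq0$. By Kempf's theorem \cite[\S4]{Kem}, the optimal $k$-rational cocharacters that send $\bar w$ into $\{w'=0\}$ form a torsor under the $k$-points of a unipotent group. Since $\theta$ only rescales the entries of $\bar w$, it acts on this torsor. Its order is prime to $q$, so by Glauberman's lemma it fixes one of these cocharacters, say $\lambda$.

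Then $\lambda$ is a cocharacter of a maximal split torus of $\cG$ whose apartment contains $x$. Its weights on the $\bar w_i$ are nonnegative, and its weights on $\bar w'$ are positive. For small $\delta>0$, the point $x+\delta\lambda$ therefore lies in $\cB_{r'}(w)$ for some $r'<r$.
\end{proof}

\begin{lemma}\label{lem:euler}
Let a reductive subgroup $H\subset\cG$ preserve a subcomplex $\cB'\subset\cB$, with finitely many orbits of simplices. Let $H(F)$ act properly on an $F$-manifold $S$ with an invariant measure. Let $w\mapsto C(w)\subset\cB'$ be an equivariant family of convex subcomplexes, possibly empty. Assume that for each $x$ the set $S_x=\{w:x\in C(w)\}$ has finite measure and meets each orbit in a compact set. Then for every bounded invariant measurable function $f$,
\[
\int_{H(F)\backslash\cB'}\Big(\frac1{\vol H_x}\int_{S_x}f\Big)d\chi(x)=\int_{H(F)\backslash\{w\,:\,C(w)\ne\emptyset\}}f.
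\]
\end{lemma}

\begin{proof}
The hypotheses imply that each $C(w)$ is a finite complex. Let $x$ be the barycenter of a simplex $\tau$. By the definition of the quotient measure, the inner term is the integral over $H(F)\backslash S$ of $f(w)$ times the number of translates of $\tau$ in $C(w)$. The alternating sum of these numbers is $\chi(C(w))$, which is $1$ if $C(w)$ is nonempty.
\end{proof}

\heading{3.3. The volume as an oscillatory integral}

\begin{proposition}\label{prop:limit}
As $n$ runs through the integers,
\[
\frac{N_{st}(\bM,k)}{q^{(g-1)\dim G}}=\lim_{n\to\infty}\sum_\cG\int_{\cG(F)\backslash\cB}
\Big(\frac1{\vol\cG_x}\int_{\bP_x\times\fg_{x,-n}}\psi\langle\mu(z),\xi\rangle\,dz\,d\xi\Big)d\chi(x).
\]
\end{proposition}

\begin{proof}
The integral over $\bP_x\times\fg_{x,-n}$ equals
\[
\vol\{z\in\bP_x:\mu(z)\in\fg_{x,n+}\}\big/\vol\fg_{x,n+}.
\]
We claim that this tends to the volume of $\bR^0(F)\cap\bP_x$ for the fiber measure of $\mu$. Away from the singular locus of $\bR$, this follows from the implicit function theorem. So it is enough to show that a small compact open neighborhood $U$ of the singular locus contributes little for large $n$.

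Put $d=\dim G$ and treat each component of $\bR$ separately. Take an equivariant log resolution of $I$ that factors through the blow-up of $\bR$. Let $a_i$ and $b_i$ be the orders of $I$ and of the Jacobian along the exceptional divisors $D_i$. Exactly one of them, $D_1$, dominates $\bR$, and $(a_1,b_1)=(1,d-1)$. Since $\bR$ is a local complete intersection with rational singularities, $b_i\ge da_i$ for $i>1$ \cite[Theorems 0.1 and 2.1]{Mus}.

In a chart with coordinates $y$, we must bound $q^{nd}\int|y^b|\,dy$ over the part of the preimage of $U$ where $|y^a|\le Cq^{-n}$. If the chart misses $D_1$, this is at most a constant times the volume of that region, which tends to zero. Otherwise we integrate first in the coordinate defining $D_1$. The limit superior is then at most a constant times the volume of the part of $D_1$ lying over $U$, and this tends to zero as $U$ shrinks. The claim follows.

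Now apply Lemma \ref{lem:euler} to $S=\bR^0(F)$ and $C(z)=\cB_0(z)$. The set $C(z)$ is nonempty if and only if the image of $z$ in $\bM(F)$ is integral. Necessity is clear. If the image is integral, so are all invariants of $z\in V(F)$. For $r>0$ and $x\in\cB_r(z)$, the reduction of $t^rz$ then lies in the null cone, and Lemma \ref{lem:kempf} lowers $r$ to $0$ step by step.

Finally, $\bM^0(F)=\coprod_\cG\cG(F)\backslash\bR^0(F)$, and the quotient measure is $q^{\dim\bM/2}|\varpi|$. The proposition follows from \eqref{eq:vol}.
\end{proof}

\section{Stationary phase}

In this section we lower the depth $n$ in Proposition \ref{prop:limit} to zero, in steps of size $\eps$.

\heading{4.1. Irregular types}

Borrowing a term from \cite{Boa}, we call a finitely supported family $Q=(Q_r)_{r\in\eps\zz_{>0}}$ in $\fg(F)$ an \emph{irregular type} if $(t^rQ_r)$ is conjugate over $F^{sep}$ to a family $(c_r)$ in $\ft(\bar k)$. Its \emph{slopes} are the $r$ with $Q_r\neq0$. They lie in $|W|^{-1}\zz$, because some basic invariant of $Q_r$ is nonzero and the degrees of the basic invariants divide $|W|$.

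Let $L\subset G$ be the centralizer of $(c_r)$, and put $\irr Q=\irr(\sum c_rt^{-r})$. The centralizer $H\subset\cG$ of $Q$ is a form of $L/Z(G)$. Let $\bP^Q$ be the corresponding form of $\bP^L$. The spaces $H(F)$, $\fh(F)$ and $\bP^Q(F)$ carry measures as in \S3.1. The set
\[
\cB_Q=\{x\in\cB:Q_r\in\fg_{x,-r}\text{ for all }r\}
\]
is a convex subcomplex, stable under $H(F)$.

Let $x$ be a barycenter. We say that $Q$ is \emph{constant at $x$} if $Q_r\in\fg(-r)t^{-r}$ for all $r$. If $x\in\cB_Q$, then $(t^rQ_r)$ is an integral point of a closed orbit $G/L$. The orbit map is smooth, so $\cG_{x,0+}$ acts transitively on each disc of this orbit. Hence $Q$ is $\cG_{x,0+}$-conjugate to a unique type that is constant at $x$, namely its reduction. In particular, $H(F)$ has finitely many orbits of simplices in $\cB_Q$.

For $x\in\cB_Q$ and $r\in\eps\zz_{\ge0}$, put
\[
J_x(Q,r)=\frac1{\vol H_{x,0+}}\int_{\bP^Q_x\times\fh_{x,-r}}\psi\langle\mu(z),\xi\rangle\,dz\,d\xi .
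\]
We apply \S3.1 to the tuple $(Q,z,\xi)$, with $w'=\xi$. The shift of a nonzero entry of $Q$ is its slope, and the shift of $z$ is $0$. The domain of integration is then defined by the condition $x\in\cB_r(Q,z,\xi)$. Let $J'_x(Q,r)$ be the same integral, restricted to the points with $\cB_{r-\eps}(Q,z,\xi)\ne\emptyset$.

\heading{4.2. Semisimple critical points}

\begin{proposition}\label{prop:ss}
Let $x$ be a barycenter and $r>0$. Let $Q$ be constant at $x$, with all slopes greater than $r$. Then
\[
J_x(Q,r)=\sum_cq^{-(g-1)(\irr Q'-\irr Q)}J'_x(Q',r),
\]
where $c$ runs over the semisimple elements of $\fl(-r)$, and $Q'$ is obtained from $Q$ by adding the entry $Q'_r=ct^{-r}$.
\end{proposition}

\begin{proof}
Put $\eta=t^r\xi$ and $f(z,\eta)=\langle\mu(z),\eta\rangle$, so that the integrand is $\psi(t^{-r}f)$. We cut the domain into discs according to the reduction $(\bar z,\bar\eta)$.

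\smallskip
\emph{Step 1: the critical discs.} If $df\neq0$ at $(\bar z,\bar\eta)$, then $f-f(\bar z,\bar\eta)$ can be taken as one of the equivariant coordinates. After multiplication by $t^{-r}$ it ranges over a fractional ideal containing $k[[t]]$, so the disc contributes zero. By Proposition \ref{prop:P}(a), the remaining discs are those where $\mu(\bar z)=0$ and $\bar\eta$ kills $\bar z$. We call them critical.

By Lemma \ref{lem:kempf}, the domain of $J'_x$ is a union of discs. A critical disc belongs to it if and only if $\bar\eta$ is nilpotent. Necessity is clear. Conversely, a Jacobson--Morozov cocharacter of a nilpotent $\bar\eta$ contracts $\bar\eta$ to zero and has nonnegative weights on all vectors killed by $\bar\eta$. This applies to every constant type, and in particular to $Q'$.

For a critical disc, let $\bar\eta=c+e$ be the Jordan decomposition. Both parts lie in $\fl(-r)$ and kill $\bar z$. Put $L'=Z_L(c)$ and $\delta=\dim L-\dim L'$, so that $\irr Q'-\irr Q=r\delta$. By Proposition \ref{prop:P}(d), $\bar z\in\bP^{L'}$. Thus the critical discs with semisimple part $c$ correspond to the critical discs $(\bar z,e)$ of $J'_x(Q',r)$. We compare the contributions of corresponding discs.

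\smallskip
\emph{Step 2: descent of $\xi$.} Let $D\subset\fh_{x,-r}$ and $D'\subset\fh'_{x,-r}$ be the discs at $\bar\eta$, and let $\mathfrak n$ be the orthogonal complement of $\fl'$ in $\fl$. Since $\ad\bar\eta$ is invertible on $\mathfrak n$, the action map $H_{x,0+}\times D'\to D$ is a linear projection in suitable equivariant coordinates. The integral over the disc of $\bar z$ is an $H_{x,0+}$-invariant function of $\xi$. It therefore has the same average on $D$ and on $D'$.

So we may replace $(D,H)$ by $(D',H')$, at the cost of the factor
\[
\frac{\vol D/\vol H_{x,0+}}{\vol D'/\vol H'_{x,0+}}=q^{\sum_{-r<a\le0}\dim\mathfrak n(a)}=q^{r\delta}.
\]
The last equality holds because $\dim\mathfrak n(a)$ has period $1$ in $a$ and, by means of $\ad\bar\eta$, also period $r$.

\smallskip
\emph{Step 3: descent of $z$.} Choose formal coordinates $(z',y)$ on $\bP^L$ at $\bar z$ which linearize $\theta$ and $Z(L')^\circ$. Here $z'$ is a coordinate on $\bP^{L'}$ and $y$ lies in the normal space $N$. By Proposition \ref{prop:P}(c), $\dim N=2g\delta$ and $\bar\eta$ acts invertibly on $N$.

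For $\eta\in\fl'$ the function $f$ is invariant under $Z(L')^\circ$, so it has no term linear in $y$. By Proposition \ref{prop:P}(a), its quadratic term at $(\bar z,\bar\eta)$ is the nondegenerate form $b(y)=\pm\frac12\omega(\bar\eta y,y)$. The Morse lemma with parameters gives an equivariant change of $y$ after which
\[
f(z',y,\eta)=f(z',0,\eta)+b(y).
\]

Write $y=\sum_{a>0}y_at^a$. The coefficient of $t^r$ in $b(y)$ is a nondegenerate quadratic form on $\bigoplus_{0<a<r}N(a)$, which pairs $N(a)$ with $N(r-a)$. It is hyperbolic apart from the summand $N(r/2)$, whose Gauss sum is positive by Step 4 below. By \eqref{eq:disc}, integration over $y$ therefore gives the factor
\[
q^{-\frac12\sum_{0\le a<r}\dim N(a)}=q^{-r\dim N/2}=q^{-gr\delta}.
\]
Here we used that $\dim N(a)$ also has periods $1$ and $r$.

\smallskip
\emph{Step 4: the sign of the Gauss sum.} In the Higgs case, $\Lambda_{\bar z}$ is stable under $\theta$, $Z(L')^\circ$ and $\bar\eta$. Hence $\Lambda_{\bar z}\cap N$ is a graded subspace of $N$ which is its own orthogonal complement for $b$. So $b$ is hyperbolic on $N(r/2)$, and the Gauss sum is positive.

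In the Betti case, $N(r/2)=U^{2g}$ with $U=\mathfrak n(r/2)$. The form $\langle\bar\eta,[\,,]\rangle$ on $U$ is symplectic, and the entries $a_i,b_i$ of $\bar z$ preserve it. By the Campbell--Hausdorff formula, the value of $b$ at $(y_i,y_i')\in U^{2g}$ is the central coordinate of
\[
\Pi=\prod_i[y_ia_i,y'_ib_i]\in\mathrm{Heis}(U)\subset\mathrm{Heis}(U)\rtimes Sp(U).
\]
Let $\tau$ be the Weil representation of this semidirect product, with central character $\psi_0$ and dimension $h=|U|^{1/2}$ \cite{Ger}. Averaging the conjugates of an operator by the $\tau(y)$ gives its trace divided by $h$, and the $\tau(y)$ form an orthogonal basis of the space of operators. These two facts show that the average of $\tau([ya,y'b])$ over $y,y'\in U$ is $h^{-2}$ times the identity. So the average of $\tau(\Pi)$ is $h^{-2g}$ times the identity.

In the Schr\"odinger model, the parity operator $\iota$ satisfies $\tr(\tau(y,\kappa)\iota)=\psi_0(\kappa)$ for all $(y,\kappa)\in\mathrm{Heis}(U)$. Hence the average of $\psi_0\circ b$ is $h^{-2g}>0$.

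\smallskip
\emph{Step 5: removing $c$.} We are left with an integral over $z'$ and $\xi\in D'$. The integral over $\xi$ vanishes unless $\mu(z')\in\fh'_{x,r}$. In that case $\langle\mu(z'),c\rangle=O(t^{2r})$ by Proposition \ref{prop:P}(b), so $\psi\langle\mu(z'),ct^{-r}\rangle=1$. We may thus replace $\xi$ by $\xi-ct^{-r}$, and we obtain the contribution of $(\bar z,e)$ to $J'_x(Q',r)$. The total factor is $q^{r\delta-gr\delta}$, as required.
\end{proof}

\heading{4.3. Nilpotent critical points}

We do not compare $J'_x(Q,r)$ with $J_x(Q,r-\eps)$ at a single point $x$. Their difference disappears after integration over the building.

\begin{proposition}\label{prop:nil}
For every irregular type $Q$ and every $r\in\eps\zz_{>0}$,
\[
\int_{H(F)\backslash\cB_Q}\frac{J'_x(Q,r)}{[H_x:H_{x,0+}]}\,d\chi
=\int_{H(F)\backslash\cB_Q}\frac{J_x(Q,r-\eps)}{[H_x:H_{x,0+}]}\,d\chi .
\]
\end{proposition}

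\begin{proof}
Suppose first that the center of $H$ is anisotropic, so that its $F$-points form a compact group. Let $S\subset\bP^Q(F)\times\fh(F)$ be the set where $z$ is stable for $L/Z(L)$ and $\cB_{r-\eps}(Q,z,\xi)\ne\emptyset$. By Proposition \ref{prop:P}(e), the first condition removes only a null set. The action of $H(F)$ on $S$ is proper, and its orbits are closed in $V(F)\times\fg(F)$. Apply Lemma \ref{lem:euler} to the family $\cB_r(Q,z,\xi)$, and then to the family $\cB_{r-\eps}(Q,z,\xi)$. Both sides turn out to equal $\int_{H(F)\backslash S}\psi\langle\mu(z),\xi\rangle$.

Otherwise, $H$ has a nontrivial central cocharacter $\lambda$ over $F$. If $Q$ is constant at a barycenter $x$, then $\lambda$ is a $k$-rational cocharacter commuting with $\theta$. It therefore lies in a maximal split torus whose apartment contains $x$. Thus $\cB_Q$ lies in the extended building of the centralizer of $\lambda$, where translation by $\rr\lambda$ is defined.

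This translation commutes with $H(F)$. Since $\lambda$ fixes $Q$, $\bP^Q$ and $\fh$, it preserves $\cB_Q$ and both integrands. As $\lambda(t)\in H(F)$, we obtain an action of a circle on $H(F)\backslash\cB_Q$. It has no fixed points, because $H(F)$ acts on the central factor of the extended building through a lattice. Hence both Euler integrals vanish.
\end{proof}

\heading{4.4. The stringy point count}

\begin{proposition}\label{prop:count}
We have
\[
N_{st}(\bM,k)=\int_{\Theta_G}\sum_{\sigma}\sum_Q
q^{(g-1)(\dim G-\dim L^\theta-\irr Q)}\,\frac{|\bR(L^\theta)_\sigma(k)|}{|Z_{\bar G}(\theta)_\sigma(k)|}\,d\chi(\theta).
\]
Here $\sigma$ runs over $\pi_0(Z_{\bar G}(\theta))$, $Q$ runs over the types constant at the barycenter $(\theta,\sigma)$, and $L$ is the centralizer of $Q$ in $G$.
\end{proposition}

\begin{proof}
For $r\in\eps\zz$ with $0\le r\le n$, put
\[
S_n(r)=\sum_\cG\int_{\cG(F)\backslash\cB}\frac1{[\cG_x:\cG_{x,0+}]}\sum_Qq^{-(g-1)\irr Q}J_x(Q,r)\,d\chi(x),
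\]
where $Q$ runs over the types constant at $x$ with slopes in $(r,n]$. This is a finite sum. By \S4.1, it can be regrouped according to the $\cG(F)$-conjugacy class of $Q$:
\[
S_n(r)=\sum_\cG\sum_{Q/\cG(F)}q^{-(g-1)\irr Q}\int_{H(F)\backslash\cB_Q}\frac{J_x(Q,r)}{[H_x:H_{x,0+}]}\,d\chi(x).
\]
For $r>0$, apply Proposition \ref{prop:ss} to the first expression, regroup in the same way, and apply Proposition \ref{prop:nil}. This gives $S_n(r)=S_n(r-\eps)$. Therefore $S_n(n)=S_n(0)$.

In $S_n(n)$ only $Q=0$ occurs, so $S_n(n)$ is the expression under the limit in Proposition \ref{prop:limit}. To evaluate $J_x(Q,0)$, put $d=\dim L^\theta$. The integral over $\xi$ is $q^{d/2}$ if $\mu(\bar z)=0$, and is zero otherwise. By \eqref{eq:disc} and Proposition \ref{prop:P}(c), each disc with $\mu(\bar z)=0$ has volume $q^{-gd}$, and $\vol H_{x,0+}=q^{-d/2}$. Hence
\[
J_x(Q,0)=q^{-(g-1)d}\,|\bR(L^\theta)_\sigma(k)|.
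\]
Now use \eqref{eq:forms} and let $n\to\infty$. The sum over $Q$ converges by Lemma \ref{lem:Z}.
\end{proof}

\section{Characters of disconnected groups}

The \emph{codegree} of an irreducible character $\chi$ of a finite group $\Delta$ is $|\Delta|/\chi(1)$. Frobenius' formula says that
\begin{equation}\label{eq:frob}
|\Hom(\pi_1X,\Delta)|=|\Delta|\sum_{\chi\in\Irr\Delta}\big(|\Delta|/\chi(1)\big)^{2g-2}.
\end{equation}
In this section we find the codegrees of $K_\sigma(k)$, where $K$ is a possibly disconnected reductive group and $\sigma$ is an automorphism of finite order. For connected groups with connected center, see \cite{BK}. A categorical Jordan decomposition for disconnected groups is given in \cite{Sol}. Throughout, $q$ is large and $q-1$ is sufficiently divisible.

\heading{5.1. Reduction to a connected center}

We discard the components of $K$ not fixed by $\sigma$. Put $A=\pi_0(K)$, $\Sigma=A\times\langle\sigma\rangle$ and $Z=Z(K^\circ)$. Choose a torus $T_0\supset Z$ and embed $Z$ equivariantly in the torus $T'=\mathrm{Map}(\Sigma,T_0)$. Put
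\[
\tilde K=(K^\circ\times T')/Z,\qquad U=\tilde K/K^\circ=T'/Z.
\]
The group $\tilde K$ is connected reductive, with connected center $T'$.

In $(T'\rtimes(K\rtimes\langle\sigma\rangle))/Z$, the stabilizer of a pinning is an extension of $\Sigma$ by $T'$. It splits because $H^2(\Sigma,T')=0$. So the whole group is $\tilde K\rtimes\Sigma$, with $\Sigma$ acting by pinned automorphisms. Its quotient by the subgroup $K\rtimes\langle\sigma\rangle$ is a $U$-torsor, on which it acts by affine maps.

Let $\Fr$ be the Frobenius twisted by the pinned element $\sigma\in\Sigma$, and let $Y$ be the set of its fixed points on this torsor. By Lang's theorem, $Y$ is a $U^\Fr$-torsor, and $\tilde K^\Fr\rtimes A$ acts transitively on $Y$ with stabilizer isomorphic to $K_\sigma(k)$.

Let $\mathrm{Aff}$ be the group of functions $Y\to\cc^*$ that transform by a character of $U^\Fr$. Then $\tilde\Gamma=\mathrm{Aff}\rtimes A$ is a central extension of $\Gamma=\Irr(U^\Fr)\rtimes A$ by $\cc^*$. The group $\Gamma$ acts on $\Irr(\tilde K^\Fr)$ by twists and automorphisms. We write $\Gamma_\chi$ and $\tilde\Gamma_\chi$ for the stabilizers of $\chi$.

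\begin{lemma}\label{lem:clifford}
The irreducible characters of $K_\sigma(k)$ correspond to the $\Gamma$-orbits of pairs $(\chi,\rho)$, where $\chi\in\Irr(\tilde K^\Fr)$ and $\rho$ is an irreducible representation of $\tilde\Gamma_\chi$ on which $\cc^*$ acts by the identity character. The codegree of $(\chi,\rho)$ is
\[
\frac{|K^\circ_\sigma(k)|}{\chi(1)}\cdot\frac{|\Gamma_\chi|}{\rho(1)}.
\]
\end{lemma}

\begin{proof}
Representations of $K_\sigma(k)$ are equivariant vector bundles on $Y$. By Fourier analysis on $Y$, these are the representations of $\mathrm{Aff}\rtimes(\tilde K^\Fr\rtimes A)$ on which $\cc^*$ acts by the identity character. Dimensions are multiplied by $|Y|$.

We apply Clifford theory to the normal subgroup $\cc^*\times\tilde K^\Fr$. The lemma follows once we show that the intertwining operators of $\Gamma_\chi$ on the space $V_\chi$ of $\chi$ can be normalized to form a linear representation.

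Let $S$ be the group of $\Fr$-fixed points of the simply connected cover of $[\tilde K,\tilde K]$. The pull-back of $\chi$ to $S$ is multiplicity free, and its constituents form one orbit under the diagonal automorphisms \cite{Lus2}. For each quasi-simple factor of $S$, \cite[Theorem A]{Spa} gives a set of representatives of these orbits with two properties. It is stable under graph and field automorphisms, and each of its members extends to its stabilizer in the semidirect product with these automorphisms.

Take the sum of the representatives for one factor in each $A$-orbit of factors, and apply tensor induction. We obtain a representation $\Psi$ of $S\rtimes A$ such that $\Hom_S(\Psi,V_\chi)$ is a line for every $\chi$. Let $j$ span this line. For an element of $\Gamma_\chi$ with image $a\in A$, there is a unique intertwining operator $\mathcal I$ with $\mathcal I\circ j=j\circ\Psi(a)$. This normalization is multiplicative.
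\end{proof}

\heading{5.2. Generic codegrees}

By Lusztig's Jordan decomposition \cite{Lus1}, $\Irr(\tilde K^\Fr)$ is parameterized by the classes of pairs $(y,\lambda)$. Here $y$ is a semisimple element of the finite dual group, and $\lambda$ is a unipotent character of its centralizer $C(y)$. With $p=\mathrm{char}\,k$, we have
\begin{equation}\label{eq:deg}
\chi_{y,\lambda}(1)=\lambda(1)\,|\tilde K^\Fr|_{p'}/|C(y)|_{p'}.
\end{equation}
The parameterization is compatible with twists and automorphisms by \cite[Theorem 7.1]{DM} and \cite[Theorem 3.1]{CS}. The unipotent characters, their degree polynomials and the action of automorphisms on them depend only on root data.

\begin{proposition}\label{prop:generic}
There are finitely many polynomials $m_j,f_j\in\qq[q]$, depending only on $K$ and $\sigma$, such that the list of codegrees of $K_\sigma(k)$ consists of $m_j(q)$ copies of $f_j(q)$ for each $j$.
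\end{proposition}

\begin{proof}
Identify $\bar k^*$ with the prime-to-$p$ part of $\qq/\zz$, compatibly with the roots of unity in $B$. A semisimple class is represented by a point $y$ of the dual torus fixed by $w\Fr$, for some $w$ in the Weyl group of $\tilde K$. Write $y=\mathbf y/(q^e-1)$, where $e$ is a common multiple of the orders of the $w\sigma$ and $\mathbf y$ is an integer vector with entries in $[0,q^e-1)$.

To $(y,w,\lambda)$ we attach its \emph{type}. It consists of $w$, $\lambda$, the roots vanishing on $y$, the set of pairs $(w',a)$ with $w'a(y)-y\in\Irr(U^\Fr)$, and the class of $\tilde\Gamma_\chi$ in $H^2(\Gamma_\chi,\cc^*)$. The data preceding this class determine $\Gamma_\chi$ as a subquotient of the semidirect product of the Weyl group with $A$. So there are finitely many types. By Lemma \ref{lem:clifford} and \eqref{eq:deg}, the type determines the resulting codegrees as polynomials in $q$.

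Each type is defined by a Boolean combination of linear congruences in $\mathbf y$ whose coefficients and moduli lie in $\zz[q]$. This is clear except for the cohomology class, which is determined by its values on finitely many 2-cycles. Choose the origin of the $U$-torsor so that $\Sigma$ moves it by torsion points. A point of $Y$ is then obtained by applying $(q\sigma-1)^{-1}$ to a fixed rational vector. The cocycle of $\tilde\Gamma_\chi$ evaluates the characters $w'a(y)-y$ on the displacements of this point under $A$. Its values thus have the form $\exp(2\pi i\,l(\mathbf y))$, for linear forms $l$ over $\qq(q)$, as required.

By \cite[Theorem 1.15]{BGW}, a finite set of lattice points defined by a first-order formula in linear inequalities over $\zz[q]$ has quasi-polynomial cardinality for large $q$. So for our values of $q$, the number of triples of each type is a polynomial. The multiplicities $m_j$ are fixed rational combinations of these numbers, divided by $|U^\Fr|$. They are therefore rational functions of $q$ with infinitely many integer values at integers, and hence polynomials.
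\end{proof}

We put
\begin{equation}\label{eq:zeta}
\zeta_{K,\sigma}(q)=\sum_jm_j(q)f_j(q)^{2g-2}.
\end{equation}

\section{Stringy E-function of $\bM$}

\heading{6.1. The formula}

\begin{theorem}\label{thm:formula}
Formula \eqref{eq:main} holds in the Higgs case and in the Betti case.
\end{theorem}

\begin{proof}
For fixed $\theta$, the integrand in Proposition \ref{prop:count} is a weighted count of the $k$-points of the stack of pairs $(Q,z)$ modulo $Z_{\bar G}(\theta)$. The centralizer of $Q$ is a $\theta$-stable Levi subgroup.

Fix a Levi subgroup $L$. The $Z_{\bar G}(\theta)$-orbits of $\theta$-stable conjugates of $L$ correspond to the finitely many points of $\Theta_L$ lying over $\theta\in\Theta_G$. The stabilizer for such a point $\theta'$ is $Z_{N_L}(\theta')$. These data are constant along each open simplex of $\Theta_G$, because $Z_{\bar G}(\theta)$, $V^\theta$ and the eigenspaces $\fg(r)$ for $r\in\eps\zz$ are constant there. So \eqref{eq:lang}, Lemma \ref{lem:Z} and Fubini's theorem for the Euler characteristic give
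\begin{equation}\label{eq:points}
N_{st}(\bM,k)=\sum_L\int_{\Theta_L}\frac{q^{(g-1)(\dim G-\dim L^\theta)}}{|A_\theta|}
\sum_{\sigma\in A_\theta}Z_L(\theta,\sigma;q)\frac{|\bR(L^\theta)_\sigma(k)|}{|(L^\theta)^\circ_\sigma(k)|}\,d\chi(\theta).
\end{equation}

By the order formula for finite reductive groups, the last denominator is $E_\sigma((L^\theta)^\circ)$ evaluated at $uv=q$. The class function
\[
\sigma\longmapsto Z_L(\theta,\sigma;q)/E_\sigma((L^\theta)^\circ)
\]
has values in $\qq(q)$ and depends only on the cyclic group generated by $\sigma$. By Artin's induction theorem, it is a $\qq(q)$-combination of permutation characters induced from cyclic subgroups.

Lift each of these subgroups to a finite cyclic group $C\subset Z_{N_L}(\theta)$. The averages over $C$ of $|\bR(L^\theta)_\sigma(k)|$ and of $E_\sigma(\bR(L^\theta))$ are the point count and the E-polynomial of $\bR(L^\theta)/C$. After clearing denominators, \eqref{eq:points} is thus an equality of point counts of $B$-schemes. Theorem \ref{thm:katz} turns it into \eqref{eq:main}.
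\end{proof}

The proof was carried out over each point of $\bM(k)$ separately. The formula therefore also holds for each connected component of $\bM$, with $\bR(L^\theta)$ replaced by its part lying over that component.

From now on $\bM$ again denotes the moduli space of Higgs pairs.

\begin{theorem}\label{thm:betti}
With $q=uv$ and $\zeta$ as in \eqref{eq:zeta},
\[
E_{st}(\bM_B)=\sum_L\int_{\Theta_L}\frac{q^{(g-1)(\dim G-\dim L^\theta)}}{|A_\theta|}
\sum_{\sigma\in A_\theta}|\pi_0(L^\theta)^\sigma|\,Z_L(\theta,\sigma;q)\,\zeta_{L^\theta,\sigma}(q)\,d\chi(\theta).
\]
Every term is regular at $q=1$, and the value of the sum there is $e_{st}(\bM)=e_{st}(\bM_B)$. In particular, for fixed $G$, the number $e_{st}(\bM)$ is a finite sum of terms $r(g)\,n^{2g-2}$ with $r\in\qq(g)$ and $n\in\qq$.
\end{theorem}

\begin{proof}
Insert \eqref{eq:frob} and Proposition \ref{prop:generic} into \eqref{eq:points}, and apply Theorem \ref{thm:katz}. Regularity at $q=1$ and the shape of the value follow from \eqref{eq:Z1}.

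The stringy Euler number is the Euler integral of the local stringy Euler numbers, and these depend only on \'etale neighborhoods. Simpson's homeomorphism $\bM\to\bM_B$ preserves the \'etale local type of every point. Hence $e_{st}(\bM)=e_{st}(\bM_B)$.
\end{proof}

The term $L=T$ of \eqref{eq:main} depends only on the images $w,w'\in W$ of $\theta,\sigma$. The $T$-conjugacy classes of compact elements over $w$ form a torsor under a compact torus whose complexified Lie algebra is $\ft^w$. The fixed locus of $w'$ on this torsor has Euler characteristic $\det(1-w'|\ft^w)$. So this term equals
\begin{equation}\label{eq:T}
\frac1{|W|}\sum_{ww'=w'w}q^{(g-1)(\dim G-\dim\ft^w)}\frac{\det(1-w'|\ft^w)}{\det(q-w'|\ft^w)}\,Z_T(w,w';q)\,E_{w'}(\bR(T^w)).
\end{equation}
Only pairs with no common nonzero fixed vector contribute. In the Betti case, such a pair contributes $Z_T(w,w';1)\,n^{2g}/|W|$ at $q=1$, where $n$ is the value at $q=1$ of the polynomial $|T^w_{w'}(k)|$.

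\heading{6.2. Two examples}

Put $s=2g-2$. For $G=SL(2)$, the space $\Theta_G$ is an interval. At one end $G^\theta=G$, and elsewhere $G^\theta=T$. At the other end $A_\theta=\zz_2$. Let $E_\pm=q^g(1\mp u)^g(1\mp v)^g$. Then \eqref{eq:main} and \eqref{eq:T} give
\[
E_{st}(\bM)=\frac{E(\bR)}{q^3-q}+\frac{q^s}2\Big(\frac{E_-}{q+1}-\frac{E_+}{q-1}\Big)
+\frac{q-1}{1-q^{1-s}}\Big(\frac{E_-}{q+1}+2^{2g}q^s\Big).
\]
For $\bM_B$ one takes $E_\pm=(q\mp1)^{2g}$. Only the two characters of $SL(2,q)$ of degree $(q-1)/2$ contribute to $\zeta(1)$, which is $2\cdot4^s$. This proves the first half of the next statement.

\begin{corollary}\label{cor:ex}
For $G=SL(2)$,
\[
e_{st}(\bM)=2^{4g-3}+2^{2g-2}\,\frac{2g+3}{2g-3}.
\]
For $G=G_2$, the number $e_{st}(\bM)$ is given by \eqref{eq:G2}. In genus two it is $30232/5$.
\end{corollary}

\begin{proof}
Let $G=G_2$. A codegree divisible by $q-1$ does not contribute to $\zeta(1)$. This excludes noncuspidal characters, and all groups whose identity component has a split central torus. The degrees used below can be found in \cite{Car}.

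For $L=G$, the space $\Theta_G$ is a triangle and only its vertices contribute. Their centralizers are $G_2$, $SL(3)$ and $SO(4)$. For these groups, the cuspidal Deligne--Lusztig characters in general position form families whose sizes vanish at $q=1$. There remain the four cuspidal unipotent characters of $G_2(q)$, six characters of $SL(3,q)$ of degree $(q-1)^2(q+1)/3$, and two characters of $SO^+(4,q)$ of degree $(q-1)^2/2$. They give
\[
(72^s+2\cdot9^s+8^s)+6\cdot9^s+2\cdot8^s.
\]

There are two classes of Levi subgroups $L\cong GL(2)$, and for both $Z_L(\theta,\sigma;1)=1/(5s-1)$. For $\theta\in L$, the contributions come from $\theta=\pm1$, with the twisted group $U(2)$ and $\zeta(1)=4^s$, and from $\theta=\mathrm{diag}(1,-1)$, with the twisted group $U(1)^2$ and $\zeta(1)=4^{s+1}$. Each has weight $1/2$. The classes $\theta\notin L$ form an interval, whose ends have $L^\theta=SL(2)$ and $L^\theta=O(2)$. The first end gives $2\cdot4^s$. At the second, $|\pi_0(L^\theta)|=2$, and half of the $\sigma$ give $O^-(2,q)$, with $\zeta(1)=4^{s+1}$. In total, each class of $L$ contributes $9\cdot4^s/(5s-1)$.

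For $L=T$ we use \eqref{eq:T} and \eqref{eq:Z1}. Here $\nu(\ft)=6s-2$, and $\nu(Y)=5s-1$ for a line $Y$. The contributing pairs are as follows.
\[
\begin{array}{c|cccc}
\langle w,w'\rangle&\zz_6&\zz_3&\zz_2&\zz_2\times\zz_2\\\hline
\text{number of pairs}&24&8&3&18\\
n&1&3&4&2\\
(6s-2)Z_T(w,w';1)&2&2&-4+\frac6{5s-1}&\frac2{5s-1}
\end{array}
\]
Adding the contributions of all $L$ gives \eqref{eq:G2}.
\end{proof}

For $SL(2)$ and $g=2$, the formula gives
\[
E_{st}(\bM_B)=1+q+17q^2+22q^3+17q^4+q^5+q^6
\]
and $e_{st}(\bM)=60$. This agrees with the cohomology of the symplectic desingularization computed in \cite{FM}. The value $2^{2g}(3g-3)/(2g-3)$ stated in the arXiv version of \cite[Corollary 5.3]{KY} is $48$ in this case, and should be replaced by that of Corollary \ref{cor:ex}. An error in one ingredient of that computation was noted in \cite{Mau}. The conclusion of \cite{KY} on desingularizations is not affected.

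\heading{6.3. Poles}

\begin{corollary}\label{cor:pole}
Let $G$ be simple and put $\nu=\nu(\ft)=(g-1)\dim G-g\rk G$. For all sufficiently large $g$, the function $E_{st}(\bM)$ has a pole along $uv=e^{2\pi i/\nu}$. In particular it is not a polynomial.
\end{corollary}

\begin{proof}
Put $q_0=e^{2\pi i/\nu}$. For large $g$ we have $\nu(Y)<\nu$ for every flat $Y\ne\ft$, and no $E_\sigma((L^\theta)^\circ)$ vanishes at $q_0$. So only \eqref{eq:T} can have a pole along $uv=q_0$, and that pole is at most simple.

Let $P(u)=\det(1-uw'|\ft^w)$. The space $\bR(T^w)$ is a commutative algebraic group whose identity component is a product of copies of $T^*\mathrm{Jac}(X)$. Hence $E_{w'}(\bR(T^w))$ is a positive multiple of $q^{g\dim\ft^w}(P(u)P(v))^g$. The residue is therefore a linear combination of the Laurent polynomials $(P(u)P(q_0/u))^g$.

The polynomials $P$ range over a finite set independent of $g$, and their zeros are roots of unity of bounded order. For large $g$, the functions $P(u)P(q_0/u)$ thus have distinct multisets of zeros. The $g$-th powers of $n$ pairwise nonproportional polynomials are linearly independent when $g\ge(n-1)^2$ \cite{Rez}. So it suffices to find one $P$ with a nonzero coefficient.

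Take for $P$ the polynomial of a Coxeter element. It arises only when $w=1$ and $w'$ is a Coxeter element, and these pairs are all conjugate. Its coefficient is a nonzero multiple of the value of $(1-q^{-\nu})Z_T(1,w';q)$ at $q_0$.

As $g\to\infty$, we have $q_0\to1$, while $\nu(Y)/\nu\to n(Y)/n(\ft)\in(0,1)$ for $0\ne Y\ne\ft$. So the chains in \eqref{eq:Z} of length $j\ge2$ contribute $O(|q_0-1|^2)$. The chain of length one contributes $(q_0-1)(\beta(0,\ft)+o(1))$.

The Lefschetz number of $w'$ on $\pp(Y)$ is $\dim Y$. By M\"obius inversion, $\beta(0,\ft)$ is its Lefschetz number on the complement of the root hyperplanes in $\pp(\ft)$. The fixed points of a Coxeter element there are its eigenlines for the primitive $h$-th roots of unity, where $h$ is the Coxeter number, and there is one such line for each primitive root. Hence $\beta(0,\ft)>0$, and the coefficient is nonzero for large $g$.
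\end{proof}

\end{document}
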